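\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,a4wide,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\pa}{\partial}
\newcommand{\var}{\mathbf{var}}
\newcommand{\spt}{\mathrm{spt}}
\newcommand{\be}{\mathbf{e}}

\title[Logarithmic decay at flat singular points]{Logarithmic decay of minimal surfaces\\ at flat singular points}
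\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a stationary varifold need not converge to a flat tangent plane at a power rate, nor even at any prescribed logarithmic rate. For every $k\ge1$ we construct a stationary varifold of multiplicity one in $\R^3$, with stable regular part, whose blow-ups at a point converge to a plane of higher multiplicity at the exact rate $(\log(1/r))^{-1/(4k)}$. This gives a negative answer to a question of Stuvard and Tonegawa. We also construct a smooth embedded minimal $4$-dimensional submanifold of $\R^8$ with an isolated singularity, at which it converges to a plane of multiplicity two at the exact rate $(\log(1/r))^{-1/2}$.\\

\textsc{AMS Math Subject Classification (2020):} 49Q05 (primary), 49Q20, 53A10, 53E10.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Stationary integral varifolds are the weak minimal surfaces which arise from min-max constructions and as long time limits of mean curvature flow. By Allard's theorem \cite{Allard}, such a varifold is smooth near any point where a tangent cone is a plane of multiplicity one. The central difficulty of the regularity theory lies in the \emph{flat singular points}, namely the singular points at which a tangent cone is a plane $T$ of multiplicity $Q\ge2$. The model cases are the branch points of classical minimal surfaces and of complex varieties. There, the blow-up at scale $r$ lies within distance $O(r^\gamma)$ of $T$, for some $\gamma>0$.

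Stuvard and Tonegawa \cite{ST} proved that a stationary hypersurface with a flat singular point is \emph{dynamically unstable}, that is, it is the initial datum of a non-constant Brakke flow, provided the blow-ups converge to $T$ at the rate $(\log(1/r))^{-\alpha}$ for some $\alpha>\frac12$. They observed that this rate holds in all known examples, and they left the following question open \cite[Introduction and Remark 3.6]{ST}:
\begin{equation}\tag{$\mathcal Q$}\label{Q}
\begin{split}
&\mbox{At a flat singular point of a stationary varifold, must the blow-ups}\\
&\mbox{converge to the tangent plane faster than $(\log(1/r))^{-1/2}$?}
\end{split}
\end{equation}
A positive answer would imply the uniqueness of flat tangent cones, but, as they point out, the question is open even when the tangent cone is known to be unique. The exponent $\frac12$ comes from their method, so it is natural to ask also:
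\begin{equation}\tag{$\mathcal Q'$}\label{Q'}
\mbox{Is there \emph{some} $\alpha>0$ for which the rate $(\log(1/r))^{-\alpha}$ always holds?}
\end{equation}

We answer both questions in the negative, already for surfaces in $\R^3$. The precise statement is Theorem \ref{t:main}.

\begin{theoremletter}\label{A}
For every integer $k\ge1$ there is a stationary $2$-varifold of multiplicity one in a ball of $\R^3$, with stable regular part, such that:
\begin{itemize}
\item[(1)] its only tangent cone at the origin is a plane $T$ of multiplicity $Q\ge2$;
\item[(2)] the distance from $T$ of its blow-up at scale $r$ is comparable to $(\log(1/r))^{-1/(4k)}$ as $r\to0^+$.
\end{itemize}
\end{theoremletter}

These surfaces have multiplicity $Q\geq9$ at the origin, and their sheets meet along junction curves. Our second result, stated precisely in Theorem \ref{t:smooth}, shows that in higher dimension and codimension neither feature is needed for slow decay.

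\begin{theoremletter}\label{B}
There is a smooth, properly embedded, minimal $4$-dimensional submanifold of a punctured ball of $\R^8$ whose only tangent cone at the origin is a plane of multiplicity two, and whose blow-up at scale $r$ has distance from that plane comparable to $(\log(1/r))^{-1/2}$.
\end{theoremletter}

To our knowledge, these are the first flat singular points of stationary integral varifolds in Euclidean space at which power decay fails. In both theorems it is the \emph{separation between the sheets} that decays slowly. Hence the rate cannot be improved by measuring the distance from a plane that depends on the scale, or from a smooth center manifold.

Let us compare with the known positive results. Power decay holds at every point of a two-dimensional area minimizing current \cite{White83}. For area minimizing currents of dimension $n$, it holds at $\Ha^{n-2}$-almost every flat singular point, by the work of De Lellis, Minter and Skorobogatova \cite{DS,DMS} and of Krummel and Wickramasekera \cite{KW}. In contrast, the product of a surface from Theorem \ref{A} with $\R^{n-2}$ has slow decay along a whole $(n-2)$-plane. Minter and Wickramasekera \cite{MW} proved power decay at flat points of density $Q$ for stationary hypersurfaces with stable regular part and no classical singularities of density less than $Q$. Theorem \ref{A} shows that this conclusion is false without the last hypothesis. Near planes of multiplicity two, Becker-Kahn, Minter and Wickramasekera \cite{BKMW} proved an $\eps$-regularity theorem under a topological condition. Theorem \ref{B} shows that, without some such condition, power decay can fail at a point of density two.

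Two other recent developments should be mentioned. Motegi \cite{Motegi} replaced the decay assumption of \cite{ST} by smallness of the limit superior of the excess. His theorem applies to our hypersurfaces, at flat points where that of \cite{ST} does not; see Corollary \ref{c:ST}. De Lellis, Hirsch, Lihn and Spolaor \cite{DHLS} constructed flat singular points of infinite topology for suitable smooth ambient metrics. Our examples exhibit a different phenomenon, and the metric is Euclidean.

The mechanism behind both theorems is non-integrability. For cones with smooth links and multiplicity one, Allard and Almgren \cite{AA} proved power decay when all homogeneous Jacobi fields of degree one are integrable. Simon \cite{Simon} proved convergence in general by a {\L}ojasiewicz inequality, and Adams and Simon \cite{AS} produced logarithmically convergent solutions from an obstruction of suitable sign. A plane of multiplicity one has no obstruction, because homogeneous harmonic functions of degree one are linear. A plane of higher multiplicity has many more Jacobi fields of degree one, since the sheets can be connected to one another. We use the multiple valued functions
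\begin{equation}\label{models}
(x,y)\mapsto\big\{a_i|x|-a_j|y|\big\}_{i,j}\qquad\mbox{and}\qquad(z_1,z_2)\mapsto\pm\big(\sqrt{z_1z_2},\sqrt{z_1\bar z_2}\big)\,.
\end{equation}
For the first one, the area of the link turns out to be a sum of squares of the odd power sums $\sum_i 2^is_i^{2d+1}$, where $s_i\approx a_i$. As in the Prouhet--Tarry--Escott problem, the first $k$ of these sums can vanish together while the next one does not. This produces an obstruction of order $4k+2$. For the second one, each component separately is tangent to a family of complex cones, but the two complex structures are different, and this produces an obstruction of order four.

The theory of \cite{AS} does not apply here, since the links are singular or degenerate in the limit. For Theorem \ref{A} we instead solve the minimal surface equation on a polyhedral complex, in the spirit of the harmonic functions on complexes of \cite{EF,DM}, and obtain the rate from the monotonicity formula. For Theorem \ref{B} we use the equivariant reduction of Hsiang and Lawson \cite{HL} and explicit barriers, as in \cite{BDG}. We stress what is not proved: the tangent cones in our examples are unique, so the uniqueness problem is not affected, and we do not know whether the submanifold of Theorem \ref{B} minimizes area.

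The paper is organized as follows. Section \ref{s:not} contains notation and the results we quote, and section \ref{s:main} the precise statements. In section \ref{s:fold} we study the variational problem on the complex, and in section \ref{s:length} the length of the associated geodesic nets. Sections \ref{s:proof} and \ref{s:smooth} contain the proofs of the two theorems, and are independent of each other.

\section{Notation and terminology}\label{s:not}

\subsection{Basic notation}
We write $D_r\subset\R^2$ for the open disc of radius $r$ centered at the origin, and $\Omega_r:=D_r\cap\{x>0,\,y>0\}$. Polar coordinates are denoted by $(r,\varphi)$, and we set $t:=\log(1/r)$. The notation $X\asymp Y$ means that $X/Y$ is bounded above and below by positive constants. A linear subspace $T$ is identified with the orthogonal projection onto it, and $T^\perp$ is the complementary projection.

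\subsection{Varifolds}
We refer to \cite{GMT} for varifolds and sets of finite perimeter. The varifold carried by a rectifiable set $\Gamma$ with multiplicity $\theta$ is $\var(\Gamma,\theta)$. It is \emph{stationary} in an open set $U$ if $\int_\Gamma\theta\,{\rm div}_\Gamma X=0$ for all vector fields $X\in C^1_c(U)$. The regular part ${\rm Reg}\,\Gamma$ consists of the points near which $\Gamma$ is a smooth embedded submanifold. For a two-sided hypersurface, it is \emph{stable} if the second variation of area is non-negative for normal variations compactly supported in ${\rm Reg}\,\Gamma$. This is the case if there is a positive Jacobi field.

\subsection{Quoted results}
We use Allard's theorem, the constancy theorem, the smoothness of perimeter minimizers in $3$-manifolds, classical interior elliptic regularity, and the following three facts.
\begin{itemize}
\item[(R1)] There is $\eta_0=\eta_0(Q)>0$ with the following property. Let $\Omega'\Subset\Omega\subset\R^2$, and let $w\in H^1(\Omega;\R^Q)$ be a weak solution of a system ${\rm div}(\mathbf A\nabla w)=0$ with measurable coefficients and $\|\mathbf A-{\rm I}\|\le\eta_0$. Then $\|w\|_{W^{1,4}(\Omega')}\le C(Q,\Omega,\Omega')\|w\|_{L^2(\Omega)}$. This is the perturbation of the Calder\'on--Zygmund estimate due to Meyers \cite{Meyers}.
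\item[(R2)] A solution of a linear second order elliptic equation with smooth coefficients in a connected open set vanishes identically if it vanishes on a non-empty open subset \cite{Aronszajn}.
\item[(R3)] Let $N$ be a closed region with smooth boundary in a Riemannian manifold, and suppose that the mean curvature vector of $\pa N$ is non-zero and points into $N$. Let $V$ be a varifold of codimension one in $N$ with $\delta V(X)\ge0$ for all compactly supported $X$ which point weakly into $N$ along $\pa N$. Then $\spt\|V\|\cap\pa N=\emptyset$ \cite[Theorem 1]{White10}.
\end{itemize}

\section{Main results}\label{s:main}

We first state the result in codimension one. Here $T=\R^2\times\{0\}\subset\R^3$.

\begin{theorem}\label{t:main}
Let $k\ge1$ and $Q=(2^{k+1}-1)^2$. There are $r_0>0$ and $Q$ Lipschitz functions $u_\sigma\colon D_{r_0}\to\R$ such that the union $\Gamma$ of their graphs has the following properties:
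\begin{itemize}
\item[(i)] any two of the functions agree only on a set of measure zero, and $\var(\Gamma,1)$ is stationary in $D_{r_0}\times\R$;
\item[(ii)] ${\rm Reg}\,\Gamma$ is stable;
\item[(iii)] $u_\sigma(0)=0$ and $\nabla u_\sigma\to0$ at the origin, so that $\var(T,Q)$ is the unique tangent cone there;
\item[(iv)] as $r=|(x,y)|\to0$,
\[
\max_\sigma u_\sigma(x,y)-\min_\sigma u_\sigma(x,y)\;\asymp\;\max_\sigma|u_\sigma(x,y)|\;\asymp\;\frac{r}{\log^{1/(4k)}(1/r)}\,.
\]
\end{itemize}
\end{theorem}

To connect this with question \eqref{Q}, we recall the setting of \cite[Assumptions 3.1 and 3.3]{ST}.

\begin{assumption}\label{ass}
The set $U\subset\R^{n+1}$ is a bounded, strictly convex $C^2$ domain, and $\Gamma_0\subset U$ is relatively closed and countably $n$-rectifiable with $\Ha^n(\Gamma_0)<\infty$. The complement $U\setminus\Gamma_0$ is the disjoint union of finitely many, and at least two, non-empty open sets $E_{0,i}$, whose reduced boundaries cover $\Ha^n$-almost all of $\Gamma_0$. The set $\pa\Gamma_0:=\overline{\Gamma_0}\setminus U$ is not empty, and each of its points lies in the closure of $\overline{E_{0,i}}\setminus(U\cup\pa\Gamma_0)$ for at least two indices $i$. Moreover:
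\begin{itemize}
\item[(H0)] $\var(\Gamma_0,1)$ is stationary, with support $\Gamma_0$;
\item[(H1)] at the point $x_0\in\Gamma_0$, some tangent cone is $\var(T,Q)$, with $T$ a hyperplane and $Q\ge2$.
\end{itemize}
\end{assumption}

The remaining hypothesis of \cite{ST} is that the following holds for some $\alpha>\frac12$:
\begin{itemize}
\item[(H2)$_\alpha$] $|T^\perp(X-x_0)|\le\rho\,\log^{-\alpha}(1/\rho)$ for all $X\in\Gamma_0$ near $x_0$, where $\rho=|T(X-x_0)|$.
\end{itemize}

\begin{corollary}\label{c:ST}
For every $n\ge2$ and $\alpha>0$ there is a two-phase hypersurface $\Gamma_0$ satisfying Assumption \ref{ass}, with stable regular part, such that at every point of an $(n-2)$-dimensional disc the tangent cone is unique, {\rm(H1)} holds, and {\rm(H2)}$_\alpha$ fails.
\end{corollary}

By \cite[Theorem 1.1]{Motegi}, a hypersurface as in Assumption \ref{ass} with a unique flat tangent cone of multiplicity $Q\ge2$ is dynamically unstable. In particular, this is the case for these examples.

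For the second result we write $\R^8=\C\times\C\times(\R^2\otimes\R^2)$, with coordinates $(z_1,z_2,w)$, and we set $T=\{w=0\}$ and $U=\{|z_1|+|z_2|<1\}$.

\begin{theorem}\label{t:smooth}
There is a relatively closed set $M\subset U$ such that:
\begin{itemize}
\item[(i)] $M\setminus\{0\}$ is a smooth embedded minimal submanifold of dimension $4$, and $\var(M,1)$ is stationary in $U$;
\item[(ii)] $\var(T,2)$ is the unique tangent cone at the origin;
\item[(iii)] $M$ is invariant under $w\mapsto-w$, and for some $\Lambda>0$ every point of $M\setminus\{0\}$ satisfies
\[
\frac{|z_1||z_2|}{\Lambda+\log\frac1{|z_1|+|z_2|}}\le|w|^2\le\frac{|z_1||z_2|}{\Lambda+\frac1{20}\log\frac1{|z_1|+|z_2|}}\,.
\]
Moreover, $M$ projects onto $T\cap U$.
\end{itemize}
\end{theorem}

The proof of Theorem \ref{t:main} goes as follows. We take $Q$ minimal graphs over a quadrant, join them in groups along the two sides, and reflect across the two vertical planes through the sides. Thanks to the reflections, the junction curves are not free boundaries, and the graphs solve a convex variational problem. On each annulus, the solution is close to a cone as in \eqref{models}. A symmetry removes the only Jacobi field that could destroy the singular point. We then show that, if the slopes $a_i$ start in a thin region where the first $k$ odd power sums nearly vanish, they remain in that region at all smaller scales, and so they can only move slowly.

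\section{Folded minimal graphs}\label{s:fold}

Fix $k\ge1$. In sections \ref{s:fold}--\ref{s:proof}, the positive constants $c,C,C_0,C_1$ depend only on $k$. Set $m_i:=2^i$ for $0\le i\le k$. The sheets are labelled by
\[
\cS:=\{\sigma=(i,j,l)\,:\,0\le i,j\le k,\ 1\le l\le m_im_j\}\,,\qquad\#\cS=Q\,.
\]
Whenever $\sigma$ appears in a formula, $i$, $j$ and $l$ are its components. Let $L_1\subset\R^{\cS}$ be the subspace of vectors whose $\sigma$-entry depends only on $i$, and $L_2$ the subspace of those whose $\sigma$-entry depends only on $j$.

\begin{definition}
A map $u\in H^1(\Omega_1;\R^\cS)$ is \emph{admissible} if its trace on $\{y=0\}$ takes values in $L_1$ and its trace on $\{x=0\}$ takes values in $L_2$. It is \emph{odd} if $u_{(j,i,l)}(y,x)=-u_{(i,j,l)}(x,y)$.
\end{definition}

Let $\pi_1,\pi_2$ be the orthogonal projections onto $L_1,L_2$. If a vector of $L_2$ has entries $b_j$, its average over the labels with a given $i$ is $\sum_jm_jb_j/\sum_jm_j$, which does not depend on $i$. Hence $\pi_1\pi_2=\pi_2\pi_1$ is the projection onto the constant vectors, and the reflections $R_1=2\pi_1-{\rm I}$ and $R_2=2\pi_2-{\rm I}$ commute. An admissible $u$ therefore extends to a map $\tilde u\in H^1(D_1;\R^\cS)$ satisfying
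\[
\tilde u(x,-y)=R_1\tilde u(x,y)\,,\qquad\tilde u(-x,y)=R_2\tilde u(x,y)\,.
\]
The mean of $\tilde u$ on $D_r$ is obtained by applying $\pi_1\pi_2$ to the mean of $u$ on $\Omega_r$. Thus
\begin{equation}\label{mean}
\int_{D_r}\tilde u=0\qquad\mbox{for all $r<1$, if $u$ is odd.}
\end{equation}
This extension is only an analytic tool. The surface will be built from the even extensions of the single components.

Let $\eta>0$ be a small number, to be fixed in section \ref{s:proof}, and let $\chi$ be a fixed smooth cut-off function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Define
\[
F(p):=\tfrac12|p|^2+\chi(|p|/\eta)\Big(\sqrt{1+|p|^2}-1-\tfrac12|p|^2\Big)\,,\qquad p\in\R^2\,.
\]
Then $\|D^2F-{\rm I}\|\le C\eta^2\le\eta\le\eta_0$, and $F+1$ is the area integrand for $|p|\le\eta$. Given an odd admissible map $g$, let $u$ be the minimizer of $\sum_\sigma\int_{\Omega_1}F(\nabla u_\sigma)$ among the admissible maps equal to $g$ on the arc $\{r=1\}$. By uniform convexity, $u$ exists and is unique, hence it is odd. It satisfies
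\begin{equation}\label{EL}
\sum_\sigma\int_{\Omega_1}DF(\nabla u_\sigma)\cdot\nabla\phi_\sigma=0\qquad\mbox{for all admissible $\phi$ vanishing on $\{r=1\}$.}
\end{equation}
In particular, each $u_\sigma$ is a smooth solution of ${\rm div}\,DF(\nabla u_\sigma)=0$ in the open set $\Omega_1$.

We write $u=r\,v(t,\varphi)$ and $\zeta:=u-r\pa_ru=r\,v_t$. The trace of $v_\sigma$ on $\{\varphi=0\}$ depends only on $i$, and we call it $a_i(t)$. Since $u$ is odd, the trace on $\{\varphi=\pi/2\}$ is $-a_j(t)$. The deviation of $u$ from being homogeneous is measured by
\[
\eps_n^2:=\int_{n-1}^{n+2}\int_0^{\pi/2}|v_t|^2\,d\varphi\,dt\,,\qquad n\ge2\,.
\]

\begin{lemma}\label{l:est}
The map $u$ is of class $C^1$ on $\overline{\Omega_1}\cap\{0<r<1\}$. For all integers $n\ge2$ and $h\ge0$,
\begin{gather}
\big|\nabla u_\sigma-(a_i(n),-a_j(n))\big|+|v_t|\le C\eps_n\qquad\mbox{on $\{n\le t\le n+1\}$}\,,\label{cone}\\
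|a(n+1)-a(n)|\le C\eps_n\,,\label{drift}\\
\eps_{n+h}\le C_0\,(1+\eta\,e^h)\,\eps_n\,.\label{growth}
\end{gather}
\end{lemma}

\begin{proof}
For $\lambda\in(0,1)$, the map $\lambda^{-1}u(\lambda\,\cdot)$ also solves \eqref{EL}. Hence $w:=(\lambda^{-1}u(\lambda\,\cdot)-u)/(1-\lambda)$ is odd and admissible, and
\[
\sum_\sigma\int_{\Omega_1}A_\sigma\nabla w_\sigma\cdot\nabla\phi_\sigma=0
\]
for $\phi$ as in \eqref{EL}, where $A_\sigma$ is an average of values of $D^2F$. If $\psi\in H^1_0(D_1;\R^\cS)$, then
\[
\phi(x,y)=\psi(x,y)+R_1\psi(x,-y)+R_2\psi(-x,y)+R_1R_2\psi(-x,-y)
\]
is admissible. Using it as a test function, we see that $\tilde w$ solves a system ${\rm div}(\mathbf A\nabla\tilde w)=0$ in all of $D_1$, with $\|\mathbf A-{\rm I}\|\le\eta$. The coefficients in the other three quadrants are obtained from the $A_\sigma$ by conjugation with the reflections. Since $w\to\zeta$ in $L^2$ as $\lambda\to1$, the a priori estimates for such systems pass to $\tilde\zeta$. In particular, $\tilde\zeta\in W^{1,4}_{\rm loc}(D_1)$ by (R1).

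We have $\nabla\zeta_\sigma=-r\,\pa_r\nabla u_\sigma$, so $\nabla\zeta_\sigma$ controls the radial-radial and the mixed entries of $D^2u_\sigma$. The equation $D^2F(\nabla u_\sigma):D^2u_\sigma=0$ controls the remaining entry. Thus $|D^2u_\sigma|\le C|\nabla\zeta_\sigma|/r$, and Morrey's inequality gives the $C^1$ regularity up to the sides.

Now replace $u$ by $e^nu(e^{-n}\,\cdot)$, so that $\eps_n^2\asymp\int_{\{e^{-2}<r<e\}}|\zeta|^2$. By (R1) and Morrey's inequality, on $\{e^{-1}\le r\le1\}$ both $|\zeta|$ and the oscillation of $\nabla u_\sigma$ are at most $C\eps_n$. We have $\pa_xu_\sigma=v_\sigma-\pa_tv_\sigma$ on $\{y=0\}$, and $\pa_yu_\sigma=v_\sigma-\pa_tv_\sigma$ on $\{x=0\}$. This gives \eqref{cone}, and \eqref{drift} follows from the bound on $v_t$.

For \eqref{growth} we may assume $h\ge1$, and we keep the same rescaling. Caccioppoli's inequality, with a cut-off function equal to $1$ on $D_2$, gives $\int_{D_2}|\nabla\tilde w|^2\le C\int_{D_e\setminus D_2}|\tilde w|^2$. Let $H$ be harmonic in $D_2$ with the boundary values of $\tilde w$. Testing the system with $\tilde w-H$ yields $\|\nabla(\tilde w-H)\|_{L^2(D_2)}\le\eta\|\nabla\tilde w\|_{L^2(D_2)}$. Moreover, $|\nabla H|^2$ is subharmonic. Hence, for $\rho\le1$,
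\[
\int_{D_\rho}|\nabla\tilde w|^2\le C(\rho^2+\eta^2)\int_{D_e\setminus D_2}|\tilde w|^2\,.
\]
By \eqref{mean} and Poincar\'e's inequality, letting $\lambda\to1$ we obtain $\rho^{-4}\int_{\Omega_\rho}|\zeta|^2\le C(1+\eta^2\rho^{-2})\,\eps_n^2$. The choice $\rho=e^{1-h}$ gives \eqref{growth}.
\end{proof}

Where the gradients are at most $\eta$, the truncation is not active and $u$ describes a stationary varifold. Set $W_\sigma:=\sqrt{1+|\nabla u_\sigma|^2}$ and
\begin{equation}\label{defJ}
\cJ(t):=\sum_\sigma\int_0^{\pi/2}\frac{1+(\pa_\varphi v_\sigma)^2+v_\sigma(v_\sigma-\pa_tv_\sigma)}{W_\sigma\,(1+v_\sigma^2)}\,d\varphi-\frac\pi2\,Q\,.
\end{equation}

\begin{lemma}\label{l:mono}
Suppose that $|\nabla u_\sigma|\le\eta$ for all $\sigma$ on $\{t_1\le t\le t_2\}$, where $t_1>0$. Then the sum of the varifolds carried by the graphs of the functions $u_\sigma(|x|,|y|)$ is stationary over the annulus $\{t_1<t<t_2\}$, and
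\begin{equation}\label{mono}
\cJ(t_1)-\cJ(t_2)=2\sum_\sigma\int_{t_1}^{t_2}\int_0^{\pi/2}\frac{(\pa_tv_\sigma)^2}{W_\sigma(1+v_\sigma^2)^2}\,d\varphi\,dt\,.
\end{equation}
\end{lemma}

\begin{proof}
In this region each graph is minimal and $C^1$ up to the sides of the quadrant. Integrating by parts in \eqref{EL}, we find that for each fixed $i$
\begin{equation}\label{flux}
\sum_{j,l}\frac{\pa_yu_{(i,j,l)}}{W_{(i,j,l)}}=0\qquad\mbox{on $\{y=0\}$}\,.
\end{equation}
The graphs with first index $i$ share a boundary curve in the plane $\{y=0\}$. The sum of their conormals is orthogonal to the tangent vector $(1,0,\pa_xu_\sigma)$ of this curve, and by \eqref{flux} it has no vertical component. It is therefore orthogonal to the plane $\{y=0\}$, and it cancels with the contribution of the mirror images. The same holds along $\{x=0\}$. This proves stationarity.

Next, apply the divergence theorem on the graphs over the annular sector to the vector field $X/|X|^2$, where $X$ is the position vector in $\R^3$. This field is tangent to the two mirror planes, so the sides give no contribution in total. The flux of a field $(Y',Y_3)$ through the part of the graph of $u_\sigma$ lying over a curve with unit normal $\mathbf n$ is
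\[
\int\Big(W_\sigma\,Y'\cdot\mathbf n+\frac{\nabla u_\sigma\cdot\mathbf n}{W_\sigma}\,(Y_3-Y'\cdot\nabla u_\sigma)\Big)\,d\Ha^1\,.
\]
Since $\pa_ru=v-v_t$ and $r^{-1}\pa_\varphi u=v_\varphi$, the flux of $X/|X|^2$ over the arc of radius $e^{-t}$ is the integral in \eqref{defJ}. The tangential divergence of $X/|X|^2$ is $2|X^\perp|^2/|X|^4$, where $|X^\perp|=r|\pa_tv_\sigma|/W_\sigma$ and $|X|^2=r^2(1+v_\sigma^2)$. The area element is $W_\sigma r^2\,d\varphi\,dt$, and \eqref{mono} follows.
\end{proof}

\section{The length of the limit nets}\label{s:length}

Given $a\in\R^{k+1}$, put $s_i:=a_i/\sqrt{1+a_i^2}$. The graph of $a_ix-a_jy$ over the quadrant meets the unit sphere in the geodesic arc joining the directions $(1,0,a_i)$ and $(0,1,-a_j)$. This arc has length $\frac\pi2+\arcsin(s_is_j)$. Summing over $\cS$, the total length is $\frac\pi2Q+f(s)$, where
\begin{equation}\label{deff}
f(s):=\sum_{i,j}m_im_j\arcsin(s_is_j)=\sum_{d=0}^\infty c_d\,P_d(s)^2\,,\qquad P_d(s):=\sum_im_is_i^{2d+1}\,.
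\end{equation}
Here the $c_d\in(0,1]$ are the coefficients in $\arcsin\tau=\sum_dc_d\tau^{2d+1}$. We only use $f$ for $|s|\le\frac12$. A direct computation gives
\begin{equation}\label{gradf}
\frac{\pa f}{\pa s_i}=2m_i\sqrt{1+a_i^2}\;\sum_j\frac{m_ja_j}{\sqrt{1+a_i^2+a_j^2}}\,.
\end{equation}

\begin{lemma}\label{l:alg}
The set $Z:=\{s\in\mathbb S^k:P_0(s)=\dots=P_{k-1}(s)=0\}$ is not empty, and at each of its points the numbers $|s_0|,\dots,|s_k|$ are distinct. For $0<|s|\le\frac12$,
\begin{gather}
c\,|s|^{4k+2}\le f(s)\le\tfrac12|s|\,|\nabla f(s)|\,,\label{f1}\\
f(s)\le C|s|^{4k+2}+C|s|^{4-4k}\,|\nabla f(s)|^2\,.\label{f2}
\end{gather}
\end{lemma}

\begin{proof}
The map $(P_0,\dots,P_{k-1})\colon\mathbb S^k\to\R^k$ is odd, so it has a zero by the Borsuk--Ulam theorem.

Let $s\ne0$, and let $\lambda_1,\dots,\lambda_D$ be the distinct non-zero values of the $|s_i|$. Then $P_d(s)=\sum_hn_h\lambda_h^{2d+1}$, where each $n_h$ is a signed sum of distinct powers of $2$, and hence is non-zero. By the Vandermonde determinant, $P_0(s),\dots,P_{D-1}(s)$ cannot all vanish. This has two consequences. First, $P_0,\dots,P_k$ have no common zero on $\mathbb S^k$. By homogeneity, this gives the first inequality in \eqref{f1}. Second, $D=k+1$ on $Z$. Thus the $|s_i|$ are distinct there, and by Vandermonde again the vectors $\nabla P_0,\dots,\nabla P_{k-1}$ are linearly independent on $Z$. The second inequality in \eqref{f1} follows from $s\cdot\nabla f=\sum_d(4d+2)c_dP_d^2\ge2f$.

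To prove \eqref{f2}, fix a compact neighborhood $\mathcal N$ of $Z$ in $\mathbb S^k$ on which these gradients remain independent, and put $\hat s=s/|s|$. If $\hat s\notin\mathcal N$, then $f(s)\ge c|s|^{4k-2}$, and so $|\nabla f|^2\ge4f^2/|s|^2\ge c|s|^{4k-4}f$. If $\hat s\in\mathcal N$ and $d<k$, choose $\xi$ with $|\xi|\le C$ and $\nabla P_{d'}(\hat s)\cdot\xi=\delta_{dd'}$ for all $d'<k$. Then
\[
\nabla f(s)\cdot\xi=2c_d\,|s|^{2d}P_d(s)+O(|s|^{4k+1})\,.
\]
Since $|s|^{4k+1}\le C|\nabla f|$ by \eqref{f1}, we get $|P_d(s)|\le C|s|^{2-2k}|\nabla f(s)|$ for every $d<k$. The terms with $d\ge k$ contribute at most $C|s|^{4k+2}$ to $f$, and \eqref{f2} follows.
\end{proof}

We denote by $s(n)$ the vector corresponding to $a(n)$. The next lemma compares the minimizer $u$ with this finite dimensional model.

\begin{lemma}\label{l:red}
Suppose that $|\nabla u_\sigma|+|v_\sigma|\le\eta$ for all $\sigma$ on $\{n-1\le t\le n+2\}$. Then
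\begin{gather}
c\,\eps_n^2\le\cJ(n-1)-\cJ(n+2)\le C\eps_n^2\,,\label{r1}\\
|\cJ(t)-f(s(n))|\le C\eps_n^2\quad\mbox{for $n-1\le t\le n+2$}\,,\qquad|\nabla f(s(n))|\le C\eps_n\,.\label{r2}
\end{gather}
\end{lemma}

\begin{proof}
The estimate \eqref{r1} is immediate from \eqref{mono}. The bound on $\nabla f$ follows by inserting \eqref{cone} into \eqref{flux} and using \eqref{gradf}. By monotonicity and \eqref{r1}, it remains to estimate $\cJ(t)-f(s(n))$ at $t=n$.

Drop the index $\sigma$, and regard the integrand in \eqref{defJ} as a function of $v$, $v_\varphi$ and $G=v-v_t$:
\[
\frac{1+v_\varphi^2+vG}{\sqrt{1+v_\varphi^2+G^2}\;(1+v^2)}\,.
\]
Its derivative in $G$ vanishes at $G=v$. By \eqref{cone}, it therefore differs by $O(\eps_n^2)$ from $\sqrt{1+v^2+v_\varphi^2}\,/(1+v^2)$. This is the length element of the radial projection onto $\mathbb S^2$ of the curve $\varphi\mapsto(\cos\varphi,\sin\varphi,v)$. Again by \eqref{cone}, the function $v_\sigma(n,\cdot)$ is within $C\eps_n$ in $C^1$ of $a_i(n)\cos\varphi-a_j(n)\sin\varphi$, and the two functions have the same values at $\varphi=0$ and $\varphi=\pi/2$. The second one describes a geodesic, so the two lengths differ by $O(\eps_n^2)$. Summing over $\sigma$ completes the proof.
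\end{proof}

\section{Proof of Theorem \ref{t:main}}\label{s:proof}

We choose the parameters in the following order. First comes an integer $N\ge10$, depending only on $k$ and determined in \eqref{pos} below. Then we fix $\eta$ so small that the previous sections apply and $\eta\,e^{N+3}\le1$. By \eqref{growth},
\begin{equation}\label{slow}
\eps_{n+h}\le2C_0\,\eps_n\qquad\mbox{for $n\geq 2$ and $0\le h\le N+3$}\,.
\end{equation}
By \eqref{cone}, \eqref{drift} and \eqref{slow}, there is $\eta'>0$ such that
\begin{equation}\label{good}
|s(n)|+\eps_n\le\eta'\quad\Longrightarrow\quad|\nabla u_\sigma|+|v_\sigma|\le\eta\ \mbox{ for all $\sigma$ on $\{n\le t\le n+N+4\}$}\,.
\end{equation}
We call an integer $n\geq2$ \emph{good} if the left-hand side of \eqref{good} holds. The last parameter is $\delta>0$, which is taken small in terms of all the others.

\subsection{Step one: the boundary data}
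Pick $\hat s\in Z$, put $s^0:=\delta\hat s$, and let $a^0$ be the corresponding vector of slopes. By \eqref{deff},
\begin{equation}\label{init0}
f(s^0)\le C\delta^{4k+2}\,,\qquad|\nabla f(s^0)|\le C\delta^{4k+1}\,.
\end{equation}
Define
\[
\ell_\sigma:=a^0_ix-a^0_jy\,,\qquad g_\sigma:=\ell_\sigma+\delta^{4k+1}\,l\,xy(x^2-y^2)\,.
\]
The map $g$ is odd and admissible. Since the $a^0_i$ are distinct, no two components of $g$ agree identically on the arc $\{r=1\}$. Let $u$ be the corresponding minimizer.

The $\ell_\sigma$ are affine, with $|\nabla\ell_\sigma|\le\eta$. Integrating by parts and using \eqref{gradf}, \eqref{init0} and the trace inequality, we obtain
\[
\Big|\sum_\sigma\int_{\Omega_1}DF(\nabla\ell_\sigma)\cdot\nabla\phi_\sigma\Big|\le C\delta^{4k+1}\|\nabla\phi\|_{L^2}
\]
for all $\phi$ as in \eqref{EL}. The same holds with $g$ in place of $\ell$. Taking $\phi=u-g$, by uniform convexity we get $\|u-\ell\|_{H^1(\Omega_1)}\le C\delta^{4k+1}$. Since $\ell$ is homogeneous of degree one, this and \eqref{cone} give
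\begin{equation}\label{init}
\eps_n+|s(n)-s^0|\le C\delta^{4k+1}\qquad\mbox{for $n=2,3$}\,.
\end{equation}
In particular, $2$ and $3$ are good. By Taylor's formula and \eqref{init0}, $f(s(3))\le C\delta^{4k+2}$. Lemma \ref{l:red} then yields
\begin{equation}\label{initJ}
\cJ(2)\le C\delta^{4k+2}\,.
\end{equation}

\subsection{Iteration: all scales are good}
Suppose that $2,\dots,n$ are good, with $n\ge3$. By \eqref{good}, $\cJ$ is non-increasing on $[2,n+N+4]$, and Lemma \ref{l:red} applies to all indices from $3$ to $n+N+2$. By \eqref{r2} and $f\ge0$ we have $\cJ(n+N)\ge-C\eps_{n+N}^2$. Using \eqref{r1} and \eqref{slow}, we find
\begin{equation}\label{pos}
\cJ(n+3)\ge\cJ(n+N)+c\sum_{h=n+4}^{n+N-2}\eps_h^2\ge\Big(\frac{c\,(N-5)}{4C_0^2}-C\Big)\eps_{n+N}^2\ge0\,,
\end{equation}
provided $N$ is large. The constants here do not depend on $N$ or $\eta$, so this is a legitimate choice. From \eqref{r1}, \eqref{initJ} and \eqref{pos} we deduce
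\[
\eps_{n+1}^2\le C\big(\cJ(n)-\cJ(n+3)\big)\le C\delta^{4k+2}\,.
\]
By \eqref{f1} and \eqref{r2},
\[
|s(n+1)|^{4k+2}\le C\big(\cJ(n+1)+\eps_{n+1}^2\big)\le C\delta^{4k+2}\,.
\]
Thus $n+1$ is good if $\delta$ is small. By induction, every $n\ge2$ is good, $|s(n)|\le C\delta$, and $\cJ$ is non-negative and non-increasing on $[2,\infty)$.

\subsection{The rate of decay}
From now on $n$ ranges over the positive multiples of $3$, and we write
\[
\alpha_n:=|s(n)|\le C\delta\,,\qquad J_n:=\cJ(n-1)\ge0\,.
\]
By Lemma \ref{l:red}, \eqref{drift} and \eqref{slow},
\begin{equation}\label{disc}
c\,\eps_n^2\le J_n-J_{n+3}\le J_n\,,\qquad|\alpha_{n+3}-\alpha_n|\le C\eps_n\,,\qquad c\,\alpha_n^{4k+2}\le f(s(n))\le CJ_n\,.
\end{equation}
If $\alpha_n>0$, then \eqref{f2} and \eqref{r2} also give
\begin{equation}\label{dich}
J_n\le C_1\alpha_n^{4k+2}+C_1\alpha_n^{4-4k}\eps_n^2\,.
\end{equation}
By \eqref{init} and \eqref{initJ}, there is $K=K(k)\ge4C_1$ such that $J_3\le K\alpha_3^{4k+2}$. The key claim is that
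\begin{equation}\label{horn}
\alpha_n>0\quad\mbox{and}\quad J_n\le K\alpha_n^{4k+2}\qquad\mbox{for all $n$}\,.
\end{equation}

Assume that \eqref{horn} holds for some $n$. By \eqref{disc}, $\eps_n\le C\alpha_n^{2k+1}$. Hence, for small $\delta$,
\begin{equation}\label{ratio}
\alpha_{n+3}^{4k+2}\ge\Big(1-C\,\frac{\eps_n}{\alpha_n}\Big)\alpha_n^{4k+2}\ge\frac12\,\alpha_n^{4k+2}>0\,.
\end{equation}
If $J_n\le2C_1\alpha_n^{4k+2}$, then $J_{n+3}\le J_n\le4C_1\alpha_{n+3}^{4k+2}$, as required. Otherwise, \eqref{dich} gives $\eps_n\ge c\,\alpha_n^{2k-2}J_n^{1/2}$. Together with \eqref{horn}, this implies $\eps_n/J_n\ge c\,\alpha_n^{-3}$. Therefore
\[
J_{n+3}\le\Big(1-c\,\frac{\eps_n^2}{J_n}\Big)J_n\le\Big(1-\frac{c}{\alpha_n^{2}}\,\frac{\eps_n}{\alpha_n}\Big)J_n\,.
\]
Since $\alpha_n\le C\delta$, for small $\delta$ the last factor in parentheses is no larger than the one in \eqref{ratio}. Thus $J_{n+3}/\alpha_{n+3}^{4k+2}\le J_n/\alpha_n^{4k+2}\le K$. This proves \eqref{horn}. In particular, $J_n>0$ and
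\begin{equation}\label{epsalpha}
\eps_n\le C\alpha_n^{2k+1}\qquad\mbox{for all $n$}\,.
\end{equation}

\emph{Upper bound.} By \eqref{f1} and \eqref{r2}, $f(s(n))\le Cf(s(n))^{1/(4k+2)}\eps_n$. Hence $J_n\le C\eps_n^{(4k+2)/(4k+1)}$, and \eqref{disc} gives
\[
J_n-J_{n+3}\ge c\,J_n^{1+\theta}\,,\qquad\theta:=\frac{2k}{2k+1}\,.
\]
By convexity, $J_{n+3}^{-\theta}-J_n^{-\theta}\ge c$. Thus $J_n\le Cn^{-1/\theta}$, and by \eqref{disc}
\[
\alpha_n\le Cn^{-1/(4k)}\,.
\]

\emph{Lower bound.} For $n<n'$, by \eqref{disc}, the Cauchy--Schwarz inequality and \eqref{horn},
\begin{equation}\label{CS}
|\alpha_{n'}-\alpha_n|\le C\sqrt{n'J_n}\le C\sqrt{n'}\,\alpha_n^{2k+1}\,.
\end{equation}
Let $n'$ be so large that $\alpha_3\ge2\alpha_{n'}$, and let $n<n'$ be the last index with $\alpha_n\ge2\alpha_{n'}$. By \eqref{ratio}, $\alpha_n\le2\alpha_{n+3}\le4\alpha_{n'}$. Then \eqref{CS} yields $\alpha_{n'}\le C\sqrt{n'}\,\alpha_{n'}^{2k+1}$, that is, $\alpha_{n'}\ge c\,(n')^{-1/(4k)}$. We have proved that
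\begin{equation}\label{rate}
\alpha_n\asymp n^{-1/(4k)}\qquad\mbox{as $n\to\infty$}\,.
\end{equation}

\subsection{Conclusion}
Put $r_0:=e^{-3}$, and extend each $u_\sigma$ to $D_{r_0}$ as $u_\sigma(|x|,|y|)$. By \eqref{good}, these functions are $\eta$-Lipschitz and vanish at the origin. By \eqref{cone}, \eqref{drift}, \eqref{slow} and \eqref{epsalpha}, on $\{n\le t\le n+3\}$ in the first quadrant we have
\[
\nabla u_\sigma=(a_i(n),-a_j(n))+O(\alpha_n^{2k+1})\,,\qquad v_\sigma=a_i(n)\cos\varphi-a_j(n)\sin\varphi+O(\alpha_n^{2k+1})\,.
\]
This gives (iii), and the upper bounds in (iv). Moreover,
\[
\Big|\sum_im_is_i(n)\Big|\le f(s(n))^{1/2}\le C\alpha_n^{2k+1}\,,
\]
so that $\max_ia_i(n)-\min_ia_i(n)\ge c\,\alpha_n$ for large $n$. All pairs $(i,j)$ occur in $\cS$, hence
\[
\max_\sigma v_\sigma-\min_\sigma v_\sigma=(\cos\varphi+\sin\varphi)\big(\max_ia_i(n)-\min_ia_i(n)\big)+O(\alpha_n^{2k+1})\ge c\,\alpha_n\,.
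\]
With \eqref{rate}, this proves (iv).

By Lemma \ref{l:mono}, the sum of the graph varifolds is stationary away from the origin. Its mass in the ball of radius $\rho$ is $O(\rho^2)$, so a cut-off argument shows that it is stationary across the origin as well. For $\sigma\ne\sigma'$, the difference $u_\sigma-u_{\sigma'}$ solves a linear elliptic equation with smooth coefficients in $\Omega_1$, and its boundary values are not identically zero. By (R2), it does not vanish on any open set. In $\Omega_{r_0}$ both functions solve the minimal surface equation and are therefore real analytic, so they agree only on a null set. Hence the sum of the graph varifolds is $\var(\Gamma,1)$, and (i) holds.

Finally, if two of the graphs passed through a point of ${\rm Reg}\,\Gamma$, they would coincide near it, which we have just excluded. Every point of $\Gamma$ in the mirror planes lies on at least three graphs. Thus ${\rm Reg}\,\Gamma$ is a disjoint union of open subsets of smooth minimal graphs. The vertical component of the upward unit normal is a positive Jacobi field on it, and (ii) follows. \qed

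\begin{proof}[Proof of Corollary \ref{c:ST}]
Choose $k$ with $1/(4k)<\alpha$. Regard the $u_\sigma$ as functions on $D_{r_0}\times\R^{n-2}$, independent of the last $n-2$ variables. Let $U\subset\R^{n+1}$ be a ball of radius $R<r_0$ centered at the origin, and let $\Gamma_0$ be the union of the graphs in $U$. Let $E_{0,1}$ and $E_{0,2}$ be the sets of points of $U\setminus\Gamma_0$ lying above an even and an odd number of graphs, respectively. These sets are open.

Call a point \emph{simple} if it lies on exactly one graph. Near a simple point, that graph separates the two parities. Almost every point of $\Gamma_0$ is simple, and so lies in the reduced boundary of both sets. Each graph has small slope and passes through the origin, hence meets $\pa U$ transversally. If $n>2$, simple points are dense in $\pa\Gamma_0$ by the product structure. If $n=2$, the same is true for almost every $R$ by the coarea formula. This gives the condition on $\pa\Gamma_0$ in Assumption \ref{ass}. The remaining assertions follow from Theorem \ref{t:main}, at every point of $(\{0\}\times\R^{n-2}\times\{0\})\cap U$.
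\end{proof}

\section{Proof of Theorem \ref{t:smooth}}\label{s:smooth}

\subsection{Step one: reduction by symmetry}
The group $G=O(2)\times O(2)$ acts isometrically on $\R^8$ as follows. On $w\in\R^2\otimes\R^2$ it acts by the tensor product. On $z_1$ and $z_2$ it acts through the first and second factor, respectively: the rotation by $\vartheta$ acts as multiplication by $e^{2\mathrm i\vartheta}$, and the reflection in the first axis acts as conjugation. Let $\be(\vartheta)=(\cos\vartheta,\sin\vartheta)$. The common fixed space of the two reflections is
\[
\Pi=\{(x,y,h\,\be(0)\otimes\be(0))\,:\,(x,y,h)\in\R^3\}\,.
\]
For $x,y,h>0$, the orbit of the corresponding point is the embedded torus
\[
\big\{\big(xe^{2\mathrm i\vartheta_1},\,ye^{2\mathrm i\vartheta_2},\,h\,\be(\vartheta_1)\otimes\be(\vartheta_2)\big)\big\}\,,\qquad(\vartheta_1,\vartheta_2)\in\R^2/\langle(2\pi,0),(\pi,\pi)\rangle\,.
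\]
Its two coordinate vector fields are orthogonal to each other and to $\Pi$, and their lengths are $\sqrt{4x^2+h^2}$ and $\sqrt{4y^2+h^2}$. Hence, if $\Sigma$ is a smooth embedded surface in the open octant, the union $\hat\Sigma$ of the orbits of its points is a smooth embedded $4$-dimensional submanifold, and
\begin{equation}\label{weight}
\Ha^4(\hat\Sigma)=2\pi^2\int_\Sigma\omega\,d\Ha^2\,,\qquad\omega:=\sqrt{(4x^2+h^2)(4y^2+h^2)}\,.
\end{equation}
At a point of $\Sigma$, the mean curvature vector of $\hat\Sigma$ is fixed by the two reflections. It thus lies in $\Pi$ and is normal to $\Sigma$. By \eqref{weight}, $\hat\Sigma$ is minimal whenever $\Sigma$ is critical for $\int\omega\,d\Ha^2$, that is, whenever $\Sigma$ is minimal for the conformal metric $\omega\,g_{\rm eucl}$.

\subsection{Step two: barriers}
For a positive function $h=h(x,y)$, set $W=\sqrt{1+|\nabla h|^2}$ and
\begin{align*}
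\cM[h]&:=\frac{hW^3}{\omega}\Big({\rm div}\,\frac{\omega\nabla h}{W}-W\,\pa_h\omega\Big)\\
&\phantom{:}=h\big(W^2\Delta h-D^2h(\nabla h,\nabla h)\big)+hW^2\big(\nabla h\cdot\nabla_{x,y}\log\omega-\pa_h\log\omega\big)\,.
\end{align*}
The mean curvature vector of the graph in the metric $\omega\,g_{\rm eucl}$ points upwards where $\cM[h]>0$, and downwards where $\cM[h]<0$. Introduce
\[
p=\frac{xh_x}h\,,\qquad q=\frac{yh_y}h\,,\qquad A=\frac{h^2}{4x^2}\,,\qquad B=\frac{h^2}{4y^2}\,.
\]
Then $h_x^2=4Ap^2$, $hh_{xx}=4A(xp_x+p^2-p)$ and $hh_xh_yh_{xy}=16ABpq\,(yp_y+pq)$, with similar formulas in $y$. Therefore
\begin{align*}
\cM[h]={}&4A(1+4Bq^2)(xp_x+p^2-p)+4B(1+4Ap^2)(yq_y+q^2-q)-32ABpq\,(yp_y+pq)\\
&+(1+4Ap^2+4Bq^2)\Big(\frac{A(4p-1)}{1+A}+\frac{B(4q-1)}{1+B}\Big)\,.
\end{align*}
Using $1+4Ap^2=(1+A)+A(4p^2-1)$ and the analogous identity for $B$, we rearrange this as
\begin{equation}\label{M}
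\cM[h]=4Axp_x+4Byq_y+A(4p^2-1)\frac{1+4pA}{1+A}+B(4q^2-1)\frac{1+4qB}{1+B}-AB\,\mathcal R\,,
\end{equation}
where
\[
\mathcal R=16pq(p+q)-\frac{4q^2(4p-1)}{1+A}-\frac{4p^2(4q-1)}{1+B}-16\big(q^2xp_x+p^2yq_y-2pq\,yp_y\big)\,.
\]

Let $\rho:=x+y$ and $\mathcal D:=\{x>0,\ y>0,\ \rho<1\}$.

\begin{lemma}\label{l:barrier}
If $\Lambda$ is large enough, the functions
\[
h_-:=\Big(\frac{xy}{\Lambda+\log(1/\rho)}\Big)^{1/2}\,,\qquad h_+:=\Big(\frac{xy}{\Lambda+\frac1{20}\log(1/\rho)}\Big)^{1/2}
\]
satisfy $h_-<h_+$ and $\cM[h_+]<0<\cM[h_-]$ in $\mathcal D$.
\end{lemma}

\begin{proof}
Let $0<\kappa\le1$, $a=(\Lambda+\kappa\log(1/\rho))^{-1/2}$ and $h=a\sqrt{xy}$. Put $b:=\rho a'/a=\kappa a^2/2\le1/(2\Lambda)$, so that $\rho b'=2b^2$. Then
\[
A=\frac{a^2y}{4x}\,,\qquad p=\frac12+\frac{bx}\rho\,,\qquad xp_x=\frac{bxy+2b^2x^2}{\rho^2}\,,\qquad yp_y=\frac{(2b^2-b)xy}{\rho^2}\,,
\]
and symmetrically for $B$ and $q$. In the following, all error terms are uniform in $\mathcal D$. We have $AB=a^4/16$ and
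\[
\mathcal R=4-\frac1{1+A}-\frac1{1+B}+O(b)\,,
\]
so $\mathcal R$ lies between $2$ and $4$ up to an error $O(b)$. Next,
\[
4Axp_x+4Byq_y=a^2b\Big(\frac{x^2+y^2}{\rho^2}+O(b)\Big)\,,\qquad A(4p^2-1)=a^2b\,\frac y\rho\,\big(1+O(b)\big)\,,
\]
and similarly for $B(4q^2-1)$. The quotient $(x^2+y^2)/\rho^2$ lies in $[\frac12,1]$, and the two fractions in \eqref{M} lie in $[1,2+4b]$. Hence the first four terms of \eqref{M} add up to $a^2b=\kappa a^4/2$ times a number which lies between $\frac32$ and $3$, up to an error $O(b)$. Altogether,
\[
\frac34\kappa-\frac14-\frac C\Lambda\le\frac{\cM[h]}{a^4}\le\frac32\kappa-\frac18+\frac C\Lambda\,.
\]
For large $\Lambda$, the left-hand side is positive when $\kappa=1$, and the right-hand side is negative when $\kappa=\frac1{20}$.
\end{proof}

\subsection{Step three: a minimizer between the barriers}
Fix such a $\Lambda$. Let $\mathcal O:=\mathcal D\times(0,\infty)$ and $E_\pm:=\{(x,y,h)\in\mathcal O:h<h_\pm(x,y)\}$. For a set $E$ of locally finite perimeter in $\mathcal O$ and an open set $\mathcal C$, put
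\[
\cP(E;\mathcal C):=\int_{\pa^*E\cap\mathcal C\cap\mathcal O}\omega\,d\Ha^2\,.
\]
On the graph of $h_-$ we have
\begin{equation}\label{areael}
\omega W=4xy\sqrt{(1+A)(1+B)(1+4Ap^2+4Bq^2)}\le4xy\,\big(1+C(A+B)\big)^{3/2}\,,
\end{equation}
which is integrable on $\mathcal D$. By the direct method, $\cP(\,\cdot\,;\mathcal O)$ has a minimizer $E$ among the sets with $E_-\subset E\subset E_+$. Let $\Sigma\subset\mathcal O$ be the support of its perimeter measure.

By Lemma \ref{l:barrier} and (R3), applied in the metric $\omega\,g_{\rm eucl}$ to the region between the two graphs, $\Sigma$ touches neither graph. So $E$ is locally perimeter minimizing in this metric, and $\Sigma$ is a smooth, properly embedded minimal surface in $\mathcal O$. It separates the two graphs, and hence meets every vertical line over $\mathcal D$.

Let $M$ be the closure of $\hat\Sigma$ in $U$. Since $h_-<h<h_+$ on $\Sigma$,
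\[
M=\hat\Sigma\cup Y\,,\qquad Y:=U\cap\{w=0,\ z_1z_2=0\}\,.
\]
The rotation by $\pi$ in one factor of $G$ acts as $w\mapsto-w$. Thus (iii) holds. It remains to study $M$ along $Y$. Comparing $E$ with $E_-\cup(E\setminus\mathcal C)$ gives, for the open sets $\mathcal C$ with piecewise smooth boundary used below,
\begin{equation}\label{compare}
\cP(E;\mathcal C)\le\cP(E_-;\mathcal C)+\int_{\pa\mathcal C\cap\overline{E_+\setminus E_-}}\omega\,d\Ha^2\,.
\end{equation}

\subsection{Conclusion}
We first consider $Y\setminus\{0\}$. By symmetry, it is enough to study the points $X_0=(0,y_0,0)$ with $0<y_0<1$. Let $\mathcal C=\{h<\delta,\ |y-y_0|<\delta\}$. In $\overline{\mathcal C}$, the region between the barriers satisfies $x\le Ch^2$. The last term in \eqref{compare} is therefore $O(\delta^4)$, because it is the integral of a weight of size $O(\delta)$ over a set of area $O(\delta^3)$. By the implicit function theorem, the graph of $h_-$ in $\mathcal C$ has the form $x=\xi(y,h)$, with $\xi=O(h^2)$ and $\nabla\xi=O(h)$. On it, $\omega=2y_0h\,(1+O(\delta))$. So $\cP(E;\mathcal C)\le2y_0\delta^3+O(\delta^4)$, and by \eqref{weight}
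\begin{equation}\label{tube}
\Ha^4\big(M\cap\{|w|<\delta,\ ||z_2|-y_0|<\delta\}\big)\le4\pi^2y_0\,\delta^3+O(\delta^4)\,.
\end{equation}
This holds locally uniformly in $y_0$. Consequently, the measure of $M$ in the $\delta$-neighborhood of a compact subset of $Y\setminus\{0\}$ is $O(\delta^2)$. Since $\hat\Sigma$ is minimal, a cut-off argument shows that $\var(M,1)$ is stationary in $U\setminus\{0\}$.

Near $X_0$, the points of $M$ satisfy $|z_1|\le C|w|^2$, and $w\in\R^2\otimes\be(\vartheta_2)$ with $2\vartheta_2=\arg z_2$. Hence every tangent cone at $X_0$ is supported in the $4$-plane
\[
\{z_1=0,\ w\in\R^2\otimes\be(0)\}\,.
\]
By the constancy theorem, it is a positive integer multiple of this plane. By $G$-invariance, the part of the set in \eqref{tube} where $|\arg z_2|<\delta/y_0$ has measure at most $4\pi\delta^4+O(\delta^5)$. Now $4\pi$ is the volume of the product of a unit disc with the square $(-1,1)^2$, so the multiplicity is one. By Allard's theorem, $M$ is a smooth embedded minimal submanifold near $X_0$.

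We finally consider the origin, and take $\mathcal C=\{x^2+y^2<\delta^2\}$. Since $h_+=o(\delta)$ on $\overline{\mathcal C}$, the last term in \eqref{compare} is $o(\delta^4)$. On the graph of $h_-$ in $\mathcal C$ we have $A+B=o(1)\,(x/y+y/x)$, and $xy\,(x/y+y/x)^{3/2}$ is integrable. By \eqref{areael},
\[
\cP(E_-;\mathcal C)\le\int_{\Omega_\delta}4xy\,dx\,dy+o(\delta^4)=\tfrac12\delta^4+o(\delta^4)\,.
\]
On the other hand, $\omega\ge4xy$ and $\Sigma$ projects onto $\mathcal D$, so $\cP(E;\mathcal C)\ge\frac12\delta^4$. By \eqref{compare} and \eqref{weight},
\[
\Ha^4\big(M\cap\{|z_1|^2+|z_2|^2<\delta^2\}\big)=\pi^2\delta^4+o(\delta^4)\,.
\]
A cut-off argument now shows that $\var(M,1)$ is stationary in all of $U$, which completes the proof of (i). By (iii), every tangent cone at the origin is supported in $T$, and so is a constant multiple of $T$. The unit ball of $T$ has volume $\pi^2/2$, so this multiple is $2$. This proves (ii). \qed

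\end{document}
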